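\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\setlist[enumerate]{label=(\alph*)}

\title{Limit cycles in FitzHugh--Nagumo and substrate-depletion oscillators away from singular limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In this paper, we count the periodic orbits of two basic models of biological rhythms without assuming that any parameter is small. We show that the FitzHugh--Nagumo system has at most three periodic orbits, of which at most one is attracting, and we obtain the complete bifurcation diagram of these orbits. We also show that the substrate-depletion oscillator with Hill kinetics of any order and no basal conversion, which includes the Gray--Scott model, has at most two. Both bounds are attained. The proofs determine the direction of every fold of periodic orbits, using comparison with damped linear oscillators as the main tool.
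\end{abstract}

\section{Introduction}
Many cellular rhythms, such as the repetitive firing of neurons and the oscillations of glycolysis, can be explained by two interacting variables. Tyson, Chen and Novak \cite{Tyson} distinguish two mechanisms of this kind: the activator-inhibitor oscillator and the substrate-depletion oscillator. For both, one would like to know how many periodic orbits can coexist, and how they appear and disappear as the parameters vary.

Much of the rigorous theory concerns singular limits. Activator-inhibitor systems with a slow inhibitor are described by geometric singular perturbation theory \cite{KrSz}. For the substrate-depletion oscillator with a steep switch, Kristiansen and Szmolyan \cite{KS} proved existence and non-existence of relaxation oscillations by blow-up, see also \cite{JKW}. Their computations show Hopf bifurcations, folds of periodic orbits, homoclinic loops and three coexisting limit cycles, and they left the complete bifurcation diagram as an open problem. Away from singular limits, the main obstacle to a complete diagram of this type is the lack of an upper bound on the number of periodic orbits.

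\subsection{The two oscillators}
The substrate-depletion oscillator is
\begin{equation}\label{SD}
\dot x=k(x)y-x,\qquad \dot y=\eta-(\mu+k(x))y,\qquad x,y>0,
\end{equation}
with $\eta>0$, $\mu\ge0$ and an increasing conversion rate $k$. In \cite{KS}, $k=\alpha+\beta\phi(\varepsilon^{-1}(x-1))$ with $\phi$ sigmoidal and $0<\varepsilon\ll1$. We shall consider the rates
\begin{equation}\label{hill}
k(x)=\frac{\beta x^n}{1+\rho x^n},\qquad n,\beta>0,\quad\rho\ge0 .
\end{equation}
For $\rho=1$ this is a Hill function. For $\rho=\mu=0$ we obtain the Higgins--Selkov model, and for $\rho=0$, $n=2$ the Gray--Scott model \cite{GS}.

The standard activator-inhibitor oscillator is the FitzHugh--Nagumo system \cite{Fitz}
\begin{equation}\label{FHN}
\dot x=x-\tfrac13x^3-y+I,\qquad \dot y=\varepsilon(x-\kappa y),\qquad \varepsilon,\kappa>0,\quad I\in\mathbb R .
\end{equation}
A constant term in the second equation can be absorbed into $I$. Eliminating $y$ and rescaling gives the cubic oscillator
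\begin{equation}\label{cubic}
\ddot x+(x^2-\theta)\dot x+x^3+dx-\eta=0,\qquad(\theta,d,\eta)\in\mathbb R^3 .
\end{equation}
Khibnik, Krauskopf and Rousseau \cite{KKR} proposed this family as a universal model for the interaction of hysteresis and oscillation. It is also a scaling limit of the model in \cite{KS}, see Remark~\ref{rem:limit}.

\subsection{Numerics and earlier results}
Bifurcation diagrams of \eqref{FHN} and \eqref{cubic} are given in \cite{KKR,RGG}. Their global parts, in particular the folds of periodic orbits, rely on numerical computation. Conditions for uniqueness or non-existence of limit cycles appear in \cite{KauSt,Hayashi}, and the degenerate Hopf bifurcation is analysed in \cite{RZ}. When the equilibrium is unique, Chen and Xie \cite{CX} obtain one limit cycle around a source and at most two around a sink. Subfamilies of \eqref{cubic}, such as the symmetric one $\eta=0$, are treated in \cite{CC,CZ}. To our knowledge, no sharp bound was known for the whole family. The form of the equation matters: if a term linear in $x$ is added to the damping, then four limit cycles can occur \cite{DL03}.

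For \eqref{SD} with \eqref{hill}, uniqueness is known for the Higgins--Selkov model \cite{CLT}, and two limit cycles occur in the Gray--Scott model \cite{DHP}.

\subsection{Aim of paper}
We aim to prove sharp bounds for both oscillators for all parameter values, and to derive the bifurcation diagram of \eqref{cubic} from them. The central step is to show that, in each model, all nonhyperbolic periodic orbits are folds of the same direction.

Several ingredients are classical: the scaling argument of Coppel \cite{Coppel,DL96}, the division of a large orbit into a strip and two caps used by Rychkov \cite{Rychkov}, and rotated vector fields \cite{Perko}. The idea of fitting a model equation to each level of a half-orbit comes from the recent work on quintic Li\'enard systems \cite{OpenAI}. Cao, Chen and Tang \cite{CCT} developed it into criteria for a single potential well, including a criterion for the direction of folds. Those papers use the potential as coordinate and quadratic profiles as models. We use the primitive of the damping as coordinate and linear oscillators as models. This coordinate remains regular at equilibria where the damping is nonzero, which lets us treat orbits surrounding several equilibria.

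\section{A preliminary analysis}\label{sec:prelim}
\subsection{Li\'enard form}
Both oscillators can be written as
\begin{equation}\label{lien}
\dot x=v,\qquad\dot v=-f(x)v-g(x),
\end{equation}
with $f,g$ analytic. We write $F,G$ for primitives of $f,g$. For \eqref{SD}, put $r=1/k$ and $v=y-xr$, and divide the vector field by $k$. This gives
\begin{equation}\label{SDfg}
f=1+\mu r+(xr)',\qquad g=r\,(x+\mu xr-\eta).
\end{equation}
For \eqref{FHN}, put $c^2=\varepsilon\kappa/3$ and use the variables $x/c$ and $c^2t$. This gives \eqref{cubic} with
\[
\theta=c^{-2}-3,\qquad d=3(\kappa^{-1}-1)c^{-2},\qquad\eta=3Ic^{-3}.
\]
Every triple with $\theta\ge0$ and $d\ge-3\theta$ arises in this way, and we shall see that periodic orbits occur only for such triples. For these parameters the flow is dissipative, because $x^2+y^2/\varepsilon$ decreases outside a compact set.

\begin{remark}\label{rem:limit}
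Take the rate of \cite{KS} with $\phi=\frac12+\frac1\pi\arctan$, and set
\[
\alpha=\tfrac13\delta^{-2},\quad\mu=1-(3+\theta+\tfrac13d)\delta^2,\quad\beta=\pi\varepsilon\alpha^2\bigl(1+(6+\theta)\delta^2\bigr),\quad x=1+\varepsilon\delta X .
\]
Choose the production rate so that $g(1)/(\varepsilon\delta^5)$ is a fixed number. In the limit $\varepsilon\to0$, \eqref{SDfg} gives $f=\delta^2(X^2-\theta)+O(\delta^4)$ and $g'=\delta^4(3X^2+d)+O(\delta^6)$. Letting $\delta\to0$ on the time scale $\delta^2t$ therefore produces the whole family \eqref{cubic}.
\end{remark}

A periodic orbit $\Gamma$ of \eqref{lien} consists of two graphs $v=a(x)>0$ and $v=-b(x)<0$ over an interval $(x_-,x_+)$, together with two turning points at which $g(x_-)<0<g(x_+)$. The balance of the energy $\frac12v^2+G$ gives
\begin{equation}\label{balance}
\oint fv^2\,dt=\int_{x_-}^{x_+}f\,(a+b)\,dx=0 .
\end{equation}
In particular, $f$ changes sign on $\Gamma$. Let $\Pi$ be the return map on a vertical section in $v>0$, in the coordinate $\frac12v^2$. Then $\Pi'=\exp(-\int f\,dt)$. We call $\Gamma$ a \emph{negative fold} if $\Pi'=1$ and $\Pi''<0$ at $\Gamma$, and a \emph{positive fold} if $\Pi'=1$ and $\Pi''>0$. A negative fold attracts from the outside and repels from the inside. Folds have multiplicity two. For periodic orbits, the adjectives \emph{attracting} and \emph{repelling} will always include hyperbolicity.

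\subsection{Excursions}
Suppose that $f(1)=0$ and $x_-<1<x_+$. On an interval next to $x=1$ where $(x-1)f>0$, we use $u=F(x)-F(1)>0$ and the time $d\tau=f\,dt$. Then \eqref{lien} becomes
\begin{equation}\label{osc}
u_{\tau\tau}+u_\tau+\chi(u)=0,\qquad\chi=g/f,\qquad u_\tau=v .
\end{equation}
We write $\chi_R$ and $\chi_L$ for the forces obtained from $x>1$ and $x<1$. Direct differentiation gives
\begin{equation}\label{N}
\frac{d^2\chi}{du^2}=\frac N{f^5},\qquad N=f^2g''-3ff'g'+(3f'^2-ff'')g .
\end{equation}

An \emph{excursion} is a solution of \eqref{osc} that rises from $u=0$ to a nondegenerate maximum $h$ and falls back to $u=0$, with nonzero speed except at the maximum. If $f>0$ on $(1,x_+]$, the part of $\Gamma$ in $x\ge1$ is an excursion. If $f<0$ on $[x_-,1)$, so is the part in $x\le1$, traversed backwards.

For a level $z\in[0,h)$, let $a(z)$ and $b(z)$ be the rising and falling speeds, and let $D(z)$ be the time spent above $z$. Let $\partial$ denote differentiation with respect to $h$, multiplied by a positive constant, and put $P=a\,\partial a$, $Q=b\,\partial b$, $S=\partial D$. With $()'=d/dz$,
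\begin{equation}\label{level}
\begin{aligned}
a'&=-1-\chi/a,& b'&=1-\chi/b,& D'&=-1/a-1/b,\\
P'&=-P/a,& Q'&=Q/b,& S'&=P/a^3+Q/b^3 .
\end{aligned}
\end{equation}
The force may be singular at $z=0$. These six functions are nevertheless continuous there, since $\Gamma$ crosses $x=1$ transversally. Integration from the top gives $P=e^DQ>0$ and
\begin{equation}\label{area}
\tfrac12(a^2-b^2)(z)=\int_z^h(a+b)\,du>0 .
\end{equation}
Finally, start the time at the upward crossing of the level $z$, and let $\xi$ solve
\[
\mathcal J\xi:=\xi_{\tau\tau}+\xi_\tau+\chi'(u)\xi=0,\qquad\xi(0)=0,\quad\xi_\tau(0)=1 .
\]
Differentiating $u(D)=z$ with respect to the initial speed gives
\begin{equation}\label{Sxi}
S=\frac{P\,\xi(D)}{ab}.
\end{equation}

Suppose that $\Gamma$ consists of a right and a left excursion. At level $0$ they have the same $a$ and $b$, and $\oint f\,dt=D_R-D_L$. If $\Gamma$ is nonhyperbolic, they also have the same $D$, and we have
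\begin{equation}\label{Pi2}
\Pi''=S_L(0)-S_R(0)\qquad\text{with }P_R(0)=P_L(0)=1 .
\end{equation}

\section{Main results}
The cubic $x^3+dx-\eta$ has either a single real zero $x_0$, or real zeros $x_1\le x_2\le x_3$ with $x_1<x_3$. We call a periodic orbit of \eqref{cubic} \emph{large} if it surrounds all equilibria, and \emph{small} otherwise. Since $g(x_-)<0<g(x_+)$, a small orbit surrounds only $x_1$ or only $x_3$, and this zero is simple.

\begin{theorem}\label{thm:count}
For all parameter values, the FitzHugh--Nagumo system \eqref{FHN} and the cubic oscillator \eqref{cubic} have at most three periodic orbits, counted with multiplicity. The bound is attained. More precisely:
\begin{enumerate}
\item Each of $x_1,x_3$ is surrounded by at most one small orbit, and this orbit is repelling.
\item There are at most two large orbits, counted with multiplicity. A nonhyperbolic one is a negative fold. If there are two distinct large orbits, the inner one is repelling and the outer one is attracting.
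\item If there are two small orbits, there is exactly one large orbit, and it is attracting.
\end{enumerate}
\end{theorem}

In particular, two stable rhythms never coexist. The next result says for which parameters each of these orbits exists.

\begin{theorem}\label{thm:diagram}
For every $(d,\eta)$ there is a number $\theta_F\ge0$ such that the following holds for \eqref{cubic}.
\begin{enumerate}
\item An attracting periodic orbit exists if and only if $\theta>\theta_F$. There is no large orbit for $\theta<\theta_F$.
\item If $27\eta^2\le16d^3$, then $\theta_F=x_0^2$ and every periodic orbit is attracting.
\item If $27\eta^2>16d^3$, then a fold exists if and only if $\theta=\theta_F$, and $\theta_F$ is an analytic function of $(d,\eta)$ on this domain. A repelling large orbit exists exactly for $\theta$ in a nonempty bounded interval $(\theta_F,\theta_B)$. If the equilibrium is unique, then $\theta_B=x_0^2$. Otherwise the orbit ends on a graphic through $x_2$ at $\theta=\theta_B$.
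\item If $i\in\{1,3\}$ and $x_i\ne x_2$, then a small orbit around $x_i$ exists exactly for $\theta$ in a nonempty interval $(\theta_i,x_i^2)$. It is born in a Hopf bifurcation at $\theta=x_i^2$ and ends on a graphic through $x_2$ at $\theta=\theta_i$.
\end{enumerate}
\end{theorem}

Thus the folds of periodic orbits form a single analytic graph in parameter space, with no cusps and no further sheets. In the substrate-depletion oscillator the folds have the opposite direction.

\begin{theorem}\label{thm:hill}
For all $n,\beta,\eta>0$ and $\rho,\mu\ge0$, system \eqref{SD} with the rate \eqref{hill} has at most two periodic orbits, counted with multiplicity. A nonhyperbolic one is a positive fold. If there are two distinct orbits, the inner one is attracting and the outer one is repelling. For every $n>1$ and $\rho\ge0$, two orbits occur for suitable $\beta,\eta,\mu$.
\end{theorem}

\subsection{Outline}
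Section~\ref{sec:comp} contains the comparison results for excursions. The main one, Proposition~\ref{prop:N}, is proved in Appendix~\ref{app}. In Section~\ref{sec:cubic} we determine the direction of all folds of \eqref{cubic}. We prove Theorems~\ref{thm:count} and~\ref{thm:diagram} in Section~\ref{sec:proof}, and Theorem~\ref{thm:hill} in Section~\ref{sec:hill}.

\section{Comparison of excursions}\label{sec:comp}
Part (b) of the first lemma is a version of Coppel's theorem \cite{Coppel,DL96}.

\begin{lemma}\label{lem:coppel}
Consider two excursions with forces $\chi_1,\chi_2$ and heights $h_1,h_2$, such that $a_1(0)=a_2(0)$. Put $h=\min(h_1,h_2)$.
\begin{enumerate}
\item If $\chi_1>\chi_2$ on $(0,h)$, then $b_1(0)>b_2(0)$.
\item Suppose that $b_1(0)=b_2(0)$, that $\chi_1-\chi_2$ is positive on $(0,z_*)$ and negative on $(z_*,h)$ for some $z_*\in[0,h]$, and that $\chi_1(u)/u$ is strictly decreasing on $(0,h_1]$. Then $D_1(0)>D_2(0)$.
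\end{enumerate}
\end{lemma}
\begin{proof}
For any two excursions, \eqref{level} gives
\begin{equation}\label{CP}
\bigl(m\,(a_1^2-a_2^2)\bigr)'=2m\,(\chi_2-\chi_1),\qquad m=\exp\int_0^z\frac{2\,du}{a_1+a_2}.
\end{equation}
The factor $m$ is positive and finite on $[0,h]$. The same identity holds for $b_1,b_2$, with the sign of the exponent reversed.

(a) If $b_1(0)\le b_2(0)$, then $a_1<a_2$ and $b_1<b_2$ on $(0,h]$. Hence $h_1<h_2$, and \eqref{area} at $z=0$ gives $b_1(0)>b_2(0)$, a contradiction.

(b) By (a), $0<z_*<h$. By \eqref{CP}, $m(a_1^2-a_2^2)$ is negative on $(0,z_*]$ and increasing on $[z_*,h]$, and likewise for $b$. If $h_1\le h_2$, then $a_1<a_2$ and $b_1<b_2$ on $(0,h_1)$, which contradicts \eqref{area}. So $s=h_2/h_1<1$.

The function $su_1$ is an excursion of height $h_2$ and duration $D_1(0)$, with force $\tilde\chi(u)=s\chi_1(u/s)<\chi_1(u)$. Let $\tilde a,\tilde b$ be its speeds. Integrating \eqref{CP} downwards from $h_2$ gives $\tilde a<a_1$ on $[0,h_2]$, and hence $\tilde a<a_2$ on $[0,z_*]$. On $[z_*,h_2)$ we have $\tilde\chi<\chi_2$, and the same integration gives $\tilde a<a_2$ there too. Likewise $\tilde b<b_2$. Therefore $D_1(0)=\int_0^{h_2}(1/\tilde a+1/\tilde b)\,du>D_2(0)$.
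\end{proof}

\begin{lemma}\label{lem:sturm}
Consider an excursion of height $h$.
\begin{enumerate}
\item If a function $\zeta(u)>0$ on $(0,h]$ satisfies $\zeta''v^2-\zeta'\chi+\zeta\chi'\le0$ along the excursion, then $S(0)\ge0$.
\item If $\chi(z_1)=0$ for some $z_1\in(0,h)$ and $\chi$ is convex on $[z_1,h]$, then $S(0)<0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The expression in (a) equals $\mathcal J\zeta(u(\tau))$. The Wronskian $w=e^\tau(\xi\zeta_\tau-\xi_\tau\zeta)$ satisfies $w_\tau=e^\tau\xi\,\mathcal J\zeta$.

(a) Work at a level $z>0$. We have $w(0)<0$, and $w$ does not increase while $\xi>0$. At a first positive zero of $\xi$ we would have $w>0$. Hence $\xi(D)>0$, and $S(z)>0$ by \eqref{Sxi}. Now let $z\to0$.

(b) Work at the level $z_1$ and take $\zeta=u-z_1$, so that $\mathcal J\zeta\ge0$. The speed $v$ solves $\mathcal Jv=0$ and has one zero. By Sturm separation, $\xi$ has at most one zero in $(0,D]$. If $\xi(D)>0$, it follows that $\xi>0$ on $(0,D]$, so $w(D)\ge w(0)=0$. But $w(D)=-e^D\xi(D)b<0$. Thus $S(z_1)\le0$, and $S(0)<0$ because $S'>0$.
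\end{proof}

When $S_R$ and $S_L$ have the same sign, we must compare their sizes. The following result does this.

\begin{proposition}\label{prop:N}
Let $\Gamma$ be a nonhyperbolic periodic orbit of \eqref{lien} with $x_-<1<x_+$. Suppose that $(x-1)f>0$ on $[x_-,x_+]\setminus\{1\}$ and that $\Gamma$ surrounds exactly one equilibrium. If $N<0$ on $[x_-,x_+]\setminus\{1\}$, then $\Gamma$ is a negative fold. If $N>0$ there, then $\Gamma$ is a positive fold.
\end{proposition}

The direction of the folds controls the number of orbits. Replacing $f$ by $f-s$ gives a family of rotated vector fields \cite[Section 4.6]{Perko}. Thus $\partial_s\Pi>0$, and a periodic orbit for one value of $s$ is crossed outwards by the flow for every larger value.

\begin{lemma}\label{lem:count}
Suppose that, for every $s\ge0$, all nonhyperbolic periodic orbits for the damping $f-s$ are negative folds. Let $\Gamma_1$ and $\Gamma_2$ be periodic orbits of \eqref{lien} that surround the same equilibria, with $\Gamma_1$ inside $\Gamma_2$. Then $\Gamma_1$ is repelling and $\Gamma_2$ is attracting. Hence at most two orbits, counted with multiplicity, surround the same equilibria.

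The same holds for $f+s$ and positive folds, with the stabilities exchanged.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the closed annulus between the two orbits. If the claim fails, then $\Pi<\mathrm{id}$ just outside $\Gamma_1$ or just inside $\Gamma_2$. So $\mathcal A$ contains a periodic orbit for small $s>0$. The set of $s\ge0$ for which $\mathcal A$ contains a periodic orbit is closed by the Poincar\'e--Bendixson theorem, and bounded by \eqref{balance}. Let $s_*>0$ be its maximum. A periodic orbit in $\mathcal A$ for $s=s_*$ does not meet $\partial\mathcal A$. It is hyperbolic or a negative fold, and in both cases it persists for slightly larger $s$. This is a contradiction. The last statement follows by reversing time.
\end{proof}

\section{Periodic orbits of the cubic oscillator}\label{sec:cubic}
\begin{proposition}\label{prop:cubic}
Every small orbit of \eqref{cubic} is repelling and surrounds an equilibrium $x_i$ with $x_i^2>\theta$. Every nonhyperbolic large orbit is a negative fold.
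\end{proposition}

By \eqref{balance} we may assume $\theta>0$. We use the variables $x/\sqrt\theta$ and $\theta t$, and \emph{in this section only} we write $d,\eta$ for $d/\theta$, $\eta/\theta^{3/2}$. Then
\[
f=x^2-1,\qquad F=\tfrac13x^3-x,\qquad g=\nu q,\qquad q=x^3+dx-\eta,\qquad\nu=1/\theta .
\]
Let $\Gamma$ be a periodic orbit. By \eqref{balance} and the symmetry $(x,\eta)\mapsto(-x,-\eta)$, we may assume $x_-<1<x_+$. Put
\[
X=x-1,\qquad p=q'(1)=d+3,\qquad\gamma=-q(1)=\eta-p+2 .
\]
Then $q=-\gamma+pX+3X^2+X^3$, $f=X(2+X)$ and $u=\frac13X^2(3+X)$.

\subsection{Restrictions on the parameters}
Each level $u\in(0,\frac43]$ is attained at a point $x\in(1,2]$ and at a point $\bar x\in[-1,1)$. Put $\sigma=x+\bar x$. The third root of $F=F(x)$ is $-\sigma$. Hence
\[
x\bar x=\sigma^2-3,\qquad3F(x)=3\sigma-\sigma^3,\qquad3u=(2-\sigma)(1+\sigma)^2,
\]
and $\sigma$ decreases from $2$ to $1$ as $u$ increases. Also $3f(x)=(x-\bar x)(x+\sigma)$ and $3f(\bar x)=(\bar x-x)(\bar x+\sigma)$. Using $q=3F+px-\eta$, we obtain
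\begin{align}
\chi_R-\chi_L&=\frac{9\nu\sigma\,(\ell(\sigma)-\eta)}{(x-\bar x)(x+\sigma)(\bar x+\sigma)},&\ell(\sigma)&=3\sigma-\sigma^3+p\Bigl(\sigma-\frac2\sigma\Bigr),\label{ell}\\
W:=G(\bar x)-G(x)&=\nu(x-\bar x)(\eta-\Lambda(\sigma)),&\Lambda(\sigma)&=\tfrac14\sigma(2p-\sigma^2).\label{W}
\end{align}
Here $\ell(2)=\Lambda(2)=\eta-\gamma$, and
\begin{equation}\label{Lam}
\Lambda(\sigma)-\Lambda(2)=\tfrac14(2-\sigma)\bigl((1+\sigma)^2+3-2p\bigr).
\end{equation}

\begin{lemma}\label{lem:energy}
Fix a level with $\bar x\ge x_-$, and suppose that $\Lambda\le\eta$ on $[\sigma,2]$. Then $x<x_+$, $b(x)^2\ge2W$ and $\int_{\bar x}^xf\,(a+b)>0$.
\end{lemma}
\begin{proof}
On both sides of $x=1$ the speeds satisfy the first two equations of \eqref{level}, and $W'=\chi_L-\chi_R$. Put $I_a=\int_0^z(a_R-a_L)\,du$ and $I_b=\int_0^z(b_R-b_L)\,du$. As long as the right half of $\Gamma$ has not reached $x_+$,
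\[
(a_R+a_L)I_a'=a_R^2-a_L^2=2(W-I_a),\qquad(b_R+b_L)I_b'=b_R^2-b_L^2=2(W+I_b).
\]
Up to the given level, $W$ is nonnegative with finitely many zeros. These linear equations therefore give $I_a,I_b>0$. Hence $b_R^2>2W\ge0$, so $x_+$ is not reached. The integral in the statement equals $I_a+I_b$.
\end{proof}

\begin{lemma}\label{lem:apriori}
We have $p>0$, and $\gamma\ge0$ implies $p<6$. If $\Gamma$ is large, then $p>\frac32$ and $\gamma<1$.
\end{lemma}
\begin{proof}
Multiply $\ddot x+f\dot x+g=0$ by $1$, $F$ and $x$, and integrate over $\Gamma$. With \eqref{balance}, this gives $\oint g\,dt=\oint Fg\,dt=0$ and $\oint xg\,dt=\oint v^2dt$. Thus $\oint g^2dt=\nu p\oint v^2dt$, and $p>0$.

Next, we claim that
\begin{equation}\label{etamax}
\eta<\max_{[1,2]}\Lambda .
\end{equation}
Otherwise Lemma~\ref{lem:energy} applies with $\bar x=\max(x_-,-1)$. Since $f\ge0$ on the rest of $[x_-,x_+]$, this contradicts \eqref{balance}. If $p\ge6$, then \eqref{Lam} and \eqref{etamax} give $\gamma<0$.

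Let $\Gamma$ be large, and suppose that $p\le\frac32$. Then $\Lambda$ decreases on $[1,2]$, so $\eta<\Lambda(1)\le\frac12$ and $q(-1)=2-p-\eta>0$. There is therefore an equilibrium below $-1$, and $x_-<-1$. As $\Gamma$ crosses both lines $x=\pm1$, we may assume by symmetry that $\eta\ge0>\Lambda(2)$. Choose the level at which $\Lambda(\sigma)=\eta$. Lemma~\ref{lem:energy} gives $\int_{\bar x}^xf\,(a+b)>0$. Since $\sigma^2-\sigma x+x^2=3$,
\[
\Lambda(\sigma)+\Lambda(x)=\tfrac14(\sigma+x)(2p-3)\le0 .
\]
Hence $\Lambda\le-\eta$ on $[x,2]$. The reflected orbit has the parameter $-\eta$, and for it the points $\sigma$ and $-\bar x$ form a pair with sum $x$. Lemma~\ref{lem:energy} therefore also gives $\int_{-\sigma}^{\bar x}f\,(a+b)>0$. The two intervals cover $[-1,1]$, which contradicts \eqref{balance}.

So $p>\frac32$. Now \eqref{Lam} gives $\Lambda(\sigma)-\Lambda(2)\le\frac34u\le1$, and $\gamma<1$ by \eqref{etamax}.
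\end{proof}

Since $p>0$, the function $q$ increases on $|x|\ge1$. In particular $|x_2|<1$ whenever there are several equilibria.

\subsection{The right excursion of a large orbit}
\begin{lemma}\label{lem:cap}
If $\Gamma$ is large and $x_-\le-\frac12$, then $S_R(0)\ge0$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:sturm}(a) with $\zeta=f$, regarded as a function of $u$. Since $d/du=f^{-1}d/dx$,
\[
f^3\mathcal J\zeta=-2(x^2+1)v^2+\nu fR,
\]
where
\[
R=q'f-2qf'=4\gamma(1+X)-2pX-3pX^2-4X^3-X^4 .
\]
We have $f\le X(x^2+1)$ and $a>b$. It therefore suffices to prove $b^2\ge\frac12\nu XR$ wherever $R>0$.

By Lemma~\ref{lem:apriori}, $R\le4+X-\frac92X^2-4X^3$, which is negative for $X\ge\frac45$. So $R>0$ implies $X<\frac45$. Then $u<\frac98=F(-\frac12)-F(1)$, and hence $\bar x>x_-$. The formula for $R$ also gives $4\gamma(1+X)\ge R+4X^2(1+X)$, so that $\gamma-X^2\ge R/8$. At this level and all lower ones,
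\[
\eta-\Lambda\ge\gamma-\tfrac34u\ge\gamma-X^2\ge R/8 .
\]
Since $x-\bar x\ge2X$, Lemma~\ref{lem:energy} and \eqref{W} give $b^2\ge2W\ge\frac12\nu XR$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cubic}}
The function $\ell$ in \eqref{ell} is strictly concave, because $p>0$.

\emph{Small orbits.} Here $-1<x_2<x_-$, and $\Gamma$ surrounds $x_3$. Suppose that $\gamma\le0$. Then $\ell(2)\ge\eta$. At the level where $\bar x=x_2$ we have $\chi_L=0<\chi_R$, so $\ell>\eta$ there. By concavity, $\chi_R>\chi_L$ at all levels in between, which contradicts Lemma~\ref{lem:coppel}(a). Thus $\gamma>0$ and $x_3>1$. In
\[
\chi=\nu\,(x-x_1)\,\frac{x-x_2}{x+1}\,\frac{x-x_3}{x-1}
\]
the three factors are positive and increasing on $(x_2,1)$ and on $(x_3,\infty)$, while $\chi<0$ on $(1,x_3)$. So $\chi_L$ is positive and decreasing in $u$, and $\chi_L-\chi_R$ changes sign at most once, from positive to negative. Lemma~\ref{lem:coppel}(b) gives $D_L>D_R$, so $\Gamma$ is repelling.

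Now let $\Gamma$ be large and nonhyperbolic. There are four cases.

\emph{Case 1: $x_-\le-1$.} We split $\int f\,dt$ into the parts in $x>1$, $|x|<1$ and $x<-1$, and differentiate along the section. The first part contributes $S_R(0)\ge0$, by Lemma~\ref{lem:cap}. The second contributes
\[
-\int_{-1}^1f\,(P/a^3+Q/b^3)\,dx>0 .
\]
If $x_-<-1$, the third contribution is nonnegative by Lemma~\ref{lem:cap} for the reflected orbit. If $x_-=-1$, we cut at $x=-1+s$ instead. The time spent to the left of this line is $O(s^{1/2})$, its derivative is $O(s^{-1/2})$, and $f=O(s)$ there. This part therefore contributes $O(s^{1/2})$, and we let $s\to0$. In both situations $\Pi''<0$.

\emph{Case 2: $x_->-1$ and $\gamma\le0$.} Since $\ell$ is concave and $\ell(2)\ge\eta$, the difference $\chi_R-\chi_L$ changes sign at most once, from positive to negative. Moreover,
\[
\frac{\chi_R}u=\frac{-\gamma+pX+3X^2+X^3}{X^3}\cdot\frac{3\nu}{(2+X)(3+X)}
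\]
is strictly decreasing. Lemma~\ref{lem:coppel}(b) shows that $\Gamma$ is hyperbolic, so this case does not occur.

In the remaining cases $x_->-1$ and $\gamma>0$. Put $\omega=p-2$. By Lemma~\ref{lem:apriori}, $-\frac12<\omega<4$. Since $q(\pm1)<0$, we also have $\eta>|\omega|$. From \eqref{N},
\begin{align}
N/(2\nu)&=(5x^2+1)q+3x(1-x^2)(2x^2+\omega)\label{N1}\\
&=-x(1-x^2)^2+\omega(2x^3+4x)-\eta(5x^2+1)\label{N2}\\
&=-(x-1)^2\bigl[x(x+1)^2-\omega(2x-1)\bigr]-\gamma(5x^2+1).\label{N3}
\end{align}

\emph{Case 3: several equilibria.} Since $x_1+x_2+x_3=0$ and $x_3>1$, we have $x_-<x_1<-\frac12$. Lemma~\ref{lem:cap} gives $S_R(0)\ge0$. On $[x_-,x_1]$ we have $q\le0$ and $2x^2+\omega>0$. So $N<0$ there by \eqref{N1}, and $\chi_L$ is convex above the level of $x_1$. Lemma~\ref{lem:sturm}(b) gives $S_L(0)<0$, and $\Pi''<0$ by \eqref{Pi2}.

\emph{Case 4: one equilibrium.} By Proposition~\ref{prop:N}, it suffices to show that $N<0$ for $x>-1$. For $x\ge\frac12$, the bracket in \eqref{N3} is at least its value for $\omega=4$, which is $(x-1)^2(x+4)\ge0$. For $0\le x\le\frac12$, we use \eqref{N2} and the inequality
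\begin{equation}\label{small}
5x^2+1-(2x^3+4x)=(x-1)^2(1-2x)\ge0 .
\end{equation}
For $x=-t\in(-1,0)$ we have $q<0$, so \eqref{N1} is negative unless $2t^2+\omega<0$. In that case $t<\frac12$ and $\omega<0$. The inequality $q(-\frac23)<0$ gives $\eta-|\omega|>\frac{10}{27}-\frac13|\omega|>\frac15$. By \eqref{N2} and \eqref{small},
\[
N/(2\nu)\le t(1-t^2)^2-t^2-\tfrac15\le t-t^2-t^3-\tfrac15\le\tfrac5{27}-\tfrac15<0 .
\]
This completes the proof.\qed

\section{Proof of Theorems~\ref{thm:count} and~\ref{thm:diagram}}\label{sec:proof}
We return to the parameters of \eqref{cubic}, so that $p=3+d/\theta$. By Lemma~\ref{lem:apriori}, periodic orbits occur only for $\theta>0$ and $d>-3\theta$, where the flow is dissipative.

\begin{lemma}\label{lem:ae}
Let $\theta>0$ and $d>-3\theta$. For almost every initial point, the $\omega$-limit set is a periodic orbit or contains an equilibrium with $f\ge0$.
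\end{lemma}
\begin{proof}
For any other point, the $\omega$-limit set consists of equilibria with $f<0$ and connecting orbits. The fraction of time spent near these equilibria tends to one. Hence the Jacobian determinant $\exp(-\int_0^tf\,dt)$ of the flow tends to infinity at such a point. The forward images of a bounded set have bounded area, so these points form a null set by Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:hopf}
Let $x_i$ be an equilibrium with $|d|<3x_i^2$. For $\theta$ slightly below $x_i^2$ there is a periodic orbit near $x_i$, and it shrinks to $x_i$ as $\theta\to x_i^2$.
\end{lemma}
\begin{proof}
We may assume $x_i>0$. At $\theta=x_i^2$ we have $\gamma=0$ and $0<p<6$, so $\ell'(2)=\frac32(p-6)<0$. By \eqref{ell}, $\chi_R>\chi_L$ at small levels. By Lemma~\ref{lem:coppel}(a), the orbits near this weak focus spiral outwards. For smaller $\theta$ the equilibrium is a sink, and the claim follows from the continuity of the return map.
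\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Replacing $f$ by $f-s$ only increases $\theta$. So (a) and (b) follow from Proposition~\ref{prop:cubic} and Lemma~\ref{lem:count}.

Suppose that there are two small orbits. They are repelling, and the only equilibrium outside them is $x_2$, where $f<0$. By Lemma~\ref{lem:ae}, almost every point outside them converges to a large orbit. So a large orbit exists, and the innermost one attracts from the inside. By (b), it is attracting and it is the only large orbit. This proves (c), and hence the bound three.

For $\eta=0$, $d<0$ and $\theta$ slightly below $-d$, Lemma~\ref{lem:hopf} gives two small orbits, and (c) gives a third orbit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagram}]
We use the fact that a Hausdorff limit of a bounded sequence of periodic orbits is an equilibrium, a periodic orbit or a graphic \cite[Chapter 2]{Rou}. Nodes and monodromic points do not lie on such graphics. So if there are several equilibria, a graphic can contain only $x_2$.

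(a) If $\theta>\max_ix_i^2$, there is no small orbit and $f<0$ at all equilibria. As in the preceding proof, Lemma~\ref{lem:ae} gives exactly one periodic orbit, which is attracting. Let $\theta_F\ge0$ be the infimum of the values of $\theta$ that admit a large orbit.

Given $\theta>\theta_F$, take a large orbit for a smaller parameter. The flow leaves this curve outwards and converges to a large orbit from the inside. By Theorem~\ref{thm:count}(b), this orbit is attracting and no fold coexists with it. There is no hyperbolic large orbit at $\theta=\theta_F$, since it would persist.

(b) The condition means that the equilibrium is unique and $3x_0^2\le d$. We may assume $x_0\ge0$. For $0<\theta\le x_0^2$ we have $\gamma\ge0$ and $p\ge6$, and any periodic orbit would cross $x=\sqrt\theta$. Lemma~\ref{lem:apriori} excludes this. The range $\theta>x_0^2$ was treated in (a).

(c) Let $\theta$ decrease to $\theta_F$. The attracting orbits are nested and decreasing, and we claim that their limit is a periodic orbit. If the equilibrium is unique, then $|d|<3x_0^2$ and Lemma~\ref{lem:hopf} gives $\theta_F<x_0^2$. So $x_0$ is a sink at $\theta_F$ and does not lie in the limit. If there are several equilibria, Lemma~\ref{lem:apriori} gives $\theta_F\ge-\frac23d>-\frac13d\ge x_2^2$. Convergence to a graphic through $x_2$ would then force $\oint f\,dt\to-\infty$, which is impossible for attracting orbits. This proves the claim.

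By (a), the limit orbit is a fold, and folds occur only at $\theta_F$. Since $\Pi''\ne0$ and $\partial_\theta\Pi\ne0$, the implicit function theorem shows that $\theta_F$ is analytic. It also gives a repelling large orbit for $\theta$ slightly above $\theta_F$.

Suppose that a repelling large orbit $\Gamma'$ exists at $\theta'$, and let $\Gamma$ be the attracting orbit at some $\theta\in(\theta_F,\theta')$. The two curves are disjoint. If $\Gamma$ were inside $\Gamma'$, the flow at $\theta'$ would have a further large orbit between them, contrary to Theorem~\ref{thm:count}(b). So $\Gamma'$ is inside $\Gamma$, and the backward flow at $\theta$ has a second large orbit between them. Repelling large orbits therefore exist exactly on an interval $(\theta_F,\theta_B)$, and $\theta_B\le\max_ix_i^2$ by the proof of (a).

If the equilibrium is unique, such an orbit separates the sink from $\Gamma$ for all $\theta\in(\theta_F,x_0^2)$, so $\theta_B=x_0^2$. Otherwise the limit at $\theta_B$ is a graphic, because it can be neither a repelling orbit nor a fold.

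(d) By Proposition~\ref{prop:cubic}, a small orbit around $x_i$ requires $\theta<x_i^2$. By Lemma~\ref{lem:hopf}, one exists just below this value. If one exists at $\theta'$, then for $\theta\in(\theta',x_i^2)$ its interior is backward invariant and contains no equilibrium except the sink $x_i$. The interior therefore contains a periodic orbit. Since small orbits are hyperbolic, they exist exactly on an open interval $(\theta_i,x_i^2)$. The limit at $\theta_i$ is neither a periodic orbit nor the sink, so it is a graphic.
\end{proof}

\section{Proof of Theorem~\ref{thm:hill}}\label{sec:hill}
For the rate \eqref{hill}, formula \eqref{SDfg} gives $\beta f=\beta+(1+\mu)\rho-(n-1-\mu)x^{-n}$. By \eqref{balance} we may assume $n>1+\mu$. After rescaling $x$ and time,
\begin{equation}\label{hillfg}
f=1-x^{-n},\qquad g=\nu\,(\tilde\rho+x^{-n})(x+mx^{1-n}-\tilde\eta),
\end{equation}
with $n>1$, $\nu>0$ and $\tilde\rho,m\ge0$. Adding $s\ge0$ to $f$ and rescaling again gives a system of the same form. By Lemma~\ref{lem:count}, the upper bound follows if every nonhyperbolic periodic orbit of \eqref{hillfg} is a positive fold. The last factor of $g$ is convex, so every periodic orbit surrounds exactly one equilibrium.

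Substituting $x^{-n}=1-f$ and $xf=nx-(n-1)F$, where $F=x+x^{1-n}/(n-1)$, we find that $\chi$ is a positive multiple of
\[
c_0\phi_0+c_1\phi_1+\phi_2+(\text{an affine function of }u).
\]
Here
\begin{gather*}
\phi_0=\frac1f,\qquad\phi_1=x,\qquad\phi_2=\frac{x-1}f-\frac{n+1}{2n}x,\\
c_0=1-\frac{\tilde\eta}{1+m},\qquad c_1=\frac{n+1}{2n}+\frac{m(n-2-\tilde\rho)-1}{(1+\tilde\rho)(1+m)} .
\end{gather*}
Let $N_j=f^5\,d^2\phi_j/du^2$, and let $\Delta_j(u)$ be the value of $\phi_j$ on the right branch minus its value on the left branch.

\begin{lemma}\label{lem:hill}
For $x\ne1$ we have $N_0>0$, $N_1<0$ and $N_2>0$. The functions $\Delta_j$ are positive, $\Delta_0/\Delta_1$ is decreasing, and $\Delta_2/\Delta_1$ increases strictly from $0$.
\end{lemma}
\begin{proof}
Put $w=x^{-n}$. Then $N_0=f'\,((2n-1)w+n+1)/x$, $N_1=-f'f^2$ and $N_2=f'H(w)$, where
\[
H(w)=(1-w^{1/n})\bigl((2n-1)w+n+1\bigr)-3(1-w)+\frac{n+1}{2n}(1-w)^2 .
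\]
We have $H(1)=H'(1)=H''(1)=0$ and
\[
H'''(w)=n^{-3}(n^2-1)(2n-1)\,w^{1/n-3}(w-1).
\]
So $H>0$ for $w\ne1$. Since $f'>0$, this gives the three signs.

The function $\phi_2$ is analytic at $x=1$, with $\phi_2'(1)=0$. Hence $d\phi_2/du=\phi_2'/f$ is analytic on $x>0$, and it increases with $x$ because $N_2>0$. Thus $\Delta_2$ is strictly convex, with $\Delta_2(0)=\Delta_2'(0)=0$. Also $\Delta_1'=\Delta_0$ is positive and decreasing, so $\Delta_1$ is increasing and concave, with $\Delta_1(0)=0$. The claims about the quotients follow.
\end{proof}

Suppose first that $c_0>0$. If $c_1\ge0$, then $\chi_R>\chi_L$, and there is no periodic orbit by Lemma~\ref{lem:coppel}(a). If $c_1<0$, then $N>0$, and Proposition~\ref{prop:N} applies.

Suppose next that $c_0\le0$. By Lemma~\ref{lem:hill}, $(\chi_L-\chi_R)/\Delta_1$ is strictly decreasing. On the left excursion of a periodic orbit,
\[
\chi_L=\nu\,\frac{\tilde\rho+w}{w-1}\,J,\qquad J=\tilde\eta-x-mx^{1-n}.
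\]
The fraction is positive and strictly decreasing in $u$. The function $J$ is concave in $x$, with $J(x_-)>0$ and $J(1)\ge0$, so it is positive on $[x_-,1)$. If $m(n-1)>1$, then $J$ decreases with $u$. Otherwise $J$ is concave in $u$, because it equals $(m(n-1)-1)x$ plus an affine function of $u$, and $x$ is convex in $u$ on the left branch. In both cases $J/u$ is nonincreasing, so $\chi_L/u$ is strictly decreasing. By Lemma~\ref{lem:coppel}(b), the orbit is hyperbolic. This proves the upper bound.

It remains to produce two orbits. As $\beta\to\infty$ we have $\tilde\rho\to0$ and $m\to\mu/(n-1-\mu)$, and hence $c_1\to\mu-(n-1)/(2n)$. So for large $\beta$, the coefficient $c_1$ changes sign at a value of $\mu$ where $m$ is close to $1/(2n-1)$. The coefficient $c_0$ can be adjusted independently through $\eta$.

At $c_0=c_1=0$, the point $x=1$ is a weak focus, since $m(n-1)<1$. By Lemma~\ref{lem:coppel}(a), nearby orbits spiral outwards. Now make $c_1$ slightly negative. Orbits very close to the focus then spiral inwards, because $\Delta_2/\Delta_1\to0$, and a periodic orbit appears. Finally, make $c_0$ positive and much smaller. The equilibrium becomes a source, and a second periodic orbit appears.\qed

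\section{Outlook}
We have obtained sharp bounds on the number of periodic orbits for the FitzHugh--Nagumo system and for substrate depletion with Hill kinetics. Two questions remain. First, Theorem~\ref{thm:hill} does not allow a basal rate $\alpha>0$. The three limit cycles computed in \cite{KS} indicate that the bound two fails in that case, and we do not know the sharp bound over all parameters. Second, Theorem~\ref{thm:diagram} describes the bifurcation sets as graphs over $(d,\eta)$, but we have not shown that $\theta_F$ increases with $|\eta|$. That would imply that the currents $I$ for which \eqref{FHN} has an attracting periodic orbit always form an interval.

\appendix
\section{Proof of Proposition~\ref{prop:N}}\label{app}
We call $(a,b,D)$ \emph{admissible} if $0<\log(a/b)<D$. We call an excursion admissible if its data are admissible at every level in $[0,h)$. By \eqref{level}, the function $\Theta=D-\log(a/b)$ satisfies
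\begin{equation}\label{Theta}
\Theta'=\chi\,(a^{-2}-b^{-2}),\qquad\Theta(h^-)=0 .
\end{equation}
We first construct a linear oscillator with given admissible data. We then show that its value of $S$ separates the values for convex forces from those for concave forces.

\subsection{The linear oscillator}
Fix $D>0$. For $\lambda\in\mathbb R$, put $K=\frac14-\lambda$ and $s(\tau)=\sinh(\tau\sqrt\lambda)/\sqrt\lambda$, and define
\[
E=s(D),\quad C=\cosh(D\sqrt\lambda),\quad A=\int_0^De^{(D-\tau)/2}s\,d\tau,\quad B=\int_0^De^{(\tau-D)/2}s\,d\tau .
\]
These are entire functions of $\lambda$, and $2C_\lambda=DE$. Integration gives $KA=e^{D/2}-C-\frac12E$ and $KB=e^{-D/2}-C+\frac12E$. Hence
\begin{equation}\label{AB}
A+B=2\,\frac{C(\lambda)-C(\frac14)}{\lambda-\frac14},\qquad A-B=\frac{E(\lambda)-E(\frac14)}{\lambda-\frac14}.
\end{equation}
For the force $\chi=E+Ku$ we have $\xi=e^{-\tau/2}s$. The function $u=A\xi-E\int_0^\tau\xi$ solves \eqref{osc} with this force, and
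\begin{equation}\label{model}
u(0)=u(D)=0,\qquad u_\tau(0)=A,\qquad u_\tau(D)=-B .
\end{equation}
The last identity follows from the formulas for $KA$ and $KB$, together with $C^2-\lambda E^2=1$.

Put $\lambda_1=-\pi^2/D^2$ and $\lambda_*=-t_*^2/D^2$, where $\tan t_*=t_*$ and $\pi<t_*<\frac32\pi$. On $(\lambda_*,\lambda_1]$ we have $E\le0$, $E_\lambda>0$ and $C<0$. On $(\lambda_1,\infty)$, the product formula
\begin{equation}\label{prod}
s(\tau)=\tau\prod_{j\ge1}\Bigl(1+\frac{\lambda\tau^2}{j^2\pi^2}\Bigr)
\end{equation}
shows that $E$ is positive, increasing and convex, with $(\log E)_{\lambda\lambda}<0$.

\begin{lemma}\label{lem:fit}
For admissible $(a,b,D)$ there is a unique $\lambda>\lambda_*$ with $B/A=b/a$. At this value, $A>B>0$ and
\[
(B/A)_\lambda>0,\qquad\Psi_\lambda>0,\qquad\text{where }\Psi=E\,(A/B-B/A).
\]
\end{lemma}
\begin{proof}
By \eqref{AB}, $A+B>0$ for $\lambda\ge\lambda_*$. Consider
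\[
T=\frac{A-B}{A+B}=\frac{E(\frac14)-E(\lambda)}{2\,(C(\frac14)-C(\lambda))}.
\]
For $\lambda>\lambda_1$, the number $DT$ is the mean of $E_\lambda/E$ between $\lambda$ and $\frac14$, with weight $E$. Thus $T_\lambda<0$. On $(\lambda_*,\lambda_1]$, the numerator of the last fraction is positive with negative derivative, and the denominator is positive with derivative $-DE\ge0$. Again $T_\lambda<0$.

Moreover, $T\to0$ as $\lambda\to\infty$. At $\lambda_*$ we have $E=DC<0$, so
\[
T(\lambda_*)=\frac{\sinh\frac D2+\frac D2|C|}{\cosh\frac D2+|C|}>\tanh\frac D2 .
\]
Admissibility means that $0<(a-b)/(a+b)<\tanh\frac D2$. This proves all the claims except the one about $\Psi$.

The function $A/B-B/A$ is positive and decreasing. This gives $\Psi_\lambda>0$ if $\lambda\le\lambda_1$, because there $E\le0$ and $E_\lambda>0$. If $\lambda>\lambda_1$, we write
\[
\Psi=\frac EB\cdot(A-B)\cdot\Bigl(1+\frac BA\Bigr).
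\]
All three factors are positive. The first increases, since $s(\tau)/s(D)$ decreases with $\lambda$ for $0<\tau<D$, by \eqref{prod}. The second increases by \eqref{AB} and the convexity of $E$. The third has positive derivative.
\end{proof}

Multiplying the solution \eqref{model} by $a/A$, we obtain a solution with data $(a,b,D)$ for the force $c+Ku$, where $c=aE/A$. This solution is an excursion. Indeed, its speed has an odd number of zeros in $(0,D)$, and consecutive zeros are more than $D/2$ apart because $\lambda>-4\pi^2/D^2$. By \eqref{Sxi}, its value of $S$ is
\[
S^0(a,b,D,P)=\frac{Pe^{-D/2}E}{ab}=\frac{Pe^{-D/2}}{a^2-b^2}\,\Psi .
\]
The functions $K$, $c$ and $S^0$ are analytic in the data. The vector field $\mathcal Y=a^{-1}\partial_a+b^{-1}\partial_b$ preserves $a^2-b^2$, $D$ and $P$, and satisfies $\mathcal Y(b/a)>0$. Lemma~\ref{lem:fit} therefore gives
\begin{equation}\label{YS}
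\mathcal YS^0>0 .
\end{equation}

\subsection{Convex and concave forces}
\begin{lemma}\label{lem:convex}
Consider an admissible excursion. If $\chi''>0$ on $(0,h]$, then $S<S^0(a,b,D,P)$ at level $0$. If $\chi''<0$ on $(0,h]$, then $S>S^0(a,b,D,P)$ at level $0$.
\end{lemma}
\begin{proof}
We treat the convex case. In the concave case, the signs of $\delta$ and $S-S^0$ below are reversed.

At each level $z$ we fit the linear force $c+K(u-z)$ to the data of the excursion, and we put $\delta(z)=\chi(z)-c$. In \eqref{level} the force enters only through the term $-\chi\mathcal Y$. Along the fitted linear excursion itself, we have $K'=0$, $c'=K$ and $(S^0)'=P/a^3+Q/b^3$, by the uniqueness in Lemma~\ref{lem:fit}. Along the given excursion we therefore have
\begin{equation}\label{transport}
K'=-\delta\,\mathcal YK,\qquad\delta'=\chi'-K+\delta\,\mathcal Yc,\qquad(S-S^0)'=\delta\,\mathcal YS^0 .
\end{equation}

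These equations are singular at the top. To avoid this, fix $z_0>0$, and replace $\chi$ above a level $z_1<h$ by its tangent line at $z_1$, keeping the height $h$. As $z_1\to h$, the forces converge in $C^1[z_0,h]$. Hence $a,b,D,P,S$ converge locally uniformly on $[z_0,h)$. For $z_1$ close to $h$, the modified excursion is admissible on $[z_0,h)$. Near $h$ this follows from \eqref{Theta} and $\chi(h)>0$, and elsewhere from the convergence.

On $[z_1,h)$ the duration is small, so $\frac14-\chi'(z_1)>\lambda_*$ and the fitted force is the tangent line. Thus $\delta=0$, $K=\chi'$ and $S=S^0$ at $z_1$. By \eqref{transport}, $\delta'(z_1)=0$ and $\delta''(z_1^-)=\chi''(z_1)>0$. So $\delta>0$ just below $z_1$.

Suppose that $\delta$ has a largest zero $z\in[z_0,z_1)$. Then $\delta'(z)\ge0$, so $\chi(z)=c$ and $\chi'(z)\ge K$. By convexity, the force lies strictly above the fitted line at all higher levels. The two excursions above $z$ have the same $a$ and $b$, which contradicts Lemma~\ref{lem:coppel}(a). Hence $\delta>0$ on $[z_0,z_1)$, and $S<S^0$ there by \eqref{YS} and \eqref{transport}.

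Letting $z_1\to h$ and then $z_0\to0$, we obtain $\delta\ge0$ and $S\le S^0$ on $(0,h)$ for the original excursion. If $\delta$ vanished on an interval, \eqref{transport} would give $\chi''=0$ there. So $S-S^0$ is strictly increasing, and it is negative at level $0$.
\end{proof}

\subsection{Completion of the proof}
The orbit $\Gamma$ in Proposition~\ref{prop:N} consists of two excursions with the same data $(a,b,D,P)$ at level $0$. Their functions $\Theta$ therefore combine into one continuous function of $x\in[x_-,x_+]$, which vanishes at both ends. By \eqref{Theta}, its derivative is $g\,(a^{-2}-b^{-2})$. Since $a>b$, and $g$ changes sign once from negative to positive, $\Theta$ first increases and then decreases. Hence both excursions are admissible.

If $N<0$, then $\chi_R''<0<\chi_L''$ by \eqref{N}. Lemma~\ref{lem:convex} gives $S_L<S^0<S_R$ at level $0$, and $\Pi''<0$ by \eqref{Pi2}. If $N>0$, all these inequalities are reversed.\qed

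\end{document}
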